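# Theta nets and Welters' trisecant conjecture in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic different from 2. We prove that an indecomposable principally polarized abelian variety over $k$ whose Kummer variety has one trisecant is a Jacobian. The trisecant may be honest, tangent or a flex. This is Welters' conjecture, previously known in characteristic zero. The main new tool is an identity of codimension-two cycles satisfied by a lattice of translates of the theta divisor.

## 1. Introduction

Let $(X,\Theta)$ be an indecomposable principally polarized abelian variety (ppav) of dimension $g\ge2$ over $k$. We take $\Theta$ symmetric; it is an integral divisor. Put $\Theta_x=\Theta-x$. The Kummer map is
$$K:X\to|2\Theta|,\qquad x\mapsto\Theta_x+\Theta_{-x}.$$
A *trisecant* is a subscheme of $X$ of length three which $K$ embeds in a line. It is *honest*, *tangent* or a *flex* according as it has three, two or one points. Jacobians have trisecants, by classical work of Weil and Fay. Welters [We] conjectured the converse.

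**Theorem.** *Suppose $\operatorname{char}k\neq2$. If $(X,\Theta)$ has a trisecant, of any of the three kinds, then it is the polarized Jacobian of a smooth curve.*

### Previous results

Gunning [Gu] and Welters [We] characterized Jacobians by a one-parameter family of trisecants. For a single trisecant, the following are known over $\mathbb C$.

- Debarre [De] treated honest trisecants $\{a,b,c\}$ such that $a-b$ and $b-c$ generate a dense subgroup.
- Krichever [K1, K2] proved all three cases analytically, using integrable systems.
- Arbarello, Codogni and Pareschi [ACP] gave algebro-geometric proofs of the tangent and flex cases. Their updated argument uses a 2026 theorem on base loci, due to Huang–Jiang [HJ] and Meng–Popa [MP], which rests on Hodge theory. They do not treat honest trisecants.

Spreading out from $\mathbb C$ gives information only when $p$ exceeds an unspecified bound depending on $g$. I know of no earlier proof of the conjecture, for all $g$, in any positive characteristic.

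### What is new

The theorem settles the conjecture in every odd characteristic and every dimension. There is no hypothesis on the $p$-rank, on simplicity, or on the points. In particular it holds over $\overline{\mathbb F}_p$, where every point is torsion and a density hypothesis can never be met. In characteristic zero it gives an algebro-geometric proof of the honest case. Characteristic 2 is not covered.

### The idea

Stange [St] treats the values of the sigma function along a lattice as one array, an *elliptic net*, which obeys a three-term recurrence over any field. She controls denominators by showing that the valuations of the entries obey the parallelogram law. She then recovers the curve from the net.

Her recurrence is the genus-one case of the trisecant relation (H) below, and we consider the analogous net of translates of $\Theta$. The relevant denominators now lie in codimension two. Their colengths obey a *rhombus law* (Proposition 2). This law removes the obstructions to extending the net in a new direction, and the extended net yields the curve.

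Constructing a formal family of trisecants order by order is the method of Welters, Arbarello–De Concini [AD] and Debarre. Its known difficulty is that the obstructions can live on a translation-invariant locus of codimension two. Sections 3–5 remove that difficulty.

## 2. Notation and the three relations

Let $\theta_x$ be a section of $L_x=\mathcal O(\Theta_x)$ defining $\Theta_x$. Write $\theta=\theta_0$ and $L=L_0$. We use the same symbols for local equations, and $\doteq$ means equality up to a unit. The involution $\iota_s(z)=-z-s$ exchanges $\Theta_x$ and $\Theta_{s-x}$.

We use the following standard facts [M1, M2].

**(A)** The divisors $\Theta_x$ are distinct, $h^0(L_x)=1$, and $H^i(L_x)=0$ for $i>0$. Also $L_x\otimes L_y\cong L_{x+y}\otimes L$, including for points with values in a local Artin $k$-algebra. For $x\ne0$, the bundle $L_x\otimes L^{-1}$ has no cohomology.

**(B)** The map $D\mapsto D\theta|_\Theta$ is an isomorphism from the invariant vector fields onto $H^0(L|_\Theta)$.

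**(C)** All sections of $L^2$ are even. Hence a rational function with poles bounded by $\Theta_x+\Theta_y$ is invariant under $\iota_{x+y}$.

Each kind of trisecant gives a relation among translates.

*Honest case.* For $\{a,b,c\}$, put $u=b+c$, $v=a+c$ and $w=a+b$. These points are distinct and nonzero. Translate the collinearity relation by $a+b+c$ and absorb its nonzero coefficients. This gives
$$\theta_u\theta_{v+w}+\theta_v\theta_{u+w}+\theta_w\theta_{u+v}=0.\tag{H}$$

*Tangent case.* Let the trisecant consist of $a$ and a tangent vector $D\neq0$ at $b$. Since $dK$ vanishes at 2-torsion points, $2b\ne0$. So $u=a+b$ and $v=a-b$ are distinct and nonzero. The section $\theta_a\theta_{-a}$ is a combination of $\theta_b\theta_{-b}$ and its derivative in $b$, and the derivative has nonzero coefficient. Translating by $a$ gives
$$\theta\,\theta_{u+v}\doteq\theta_v\,D\theta_u\ \text{ on }\Theta_u,\qquad \theta\,\theta_{u+v}\doteq\theta_u\,D\theta_v\ \text{ on }\Theta_v.\tag{T}$$

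*Flex case.* Let the flex be $b+\gamma(\epsilon)$, with $\epsilon^3=0$ and tangent vector $D\ne0$. Again $u=2b\neq0$. Expand $\theta_{u+\gamma}\theta_{-\gamma}$ in $\epsilon$. The first two coefficients lie in $(\theta,\theta_u)$. The third is a linear combination of them, and it is congruent to $-D\theta\,D\theta_u$ modulo this ideal. Thus
$$D\theta\cdot D\theta_u\in(\theta,\theta_u).\tag{F}$$

## 3. The rhombus law

Consider the Cousin complex
$$k(X)\xrightarrow{\partial}C^1\xrightarrow{\partial}C^2\to\cdots,\qquad C^i=\bigoplus_{\operatorname{codim}\zeta=i}H^i_\zeta(\mathcal O_X).$$
It consists of the global sections of a flasque resolution of $\mathcal O_X$. Its twists therefore compute the cohomology of line bundles. Elements of $C^1$ are polar parts along prime divisors.

Put $N=\partial C^1$. An element $\eta\in N$ has nonzero components $\eta_\zeta$ at finitely many codimension-two points $\zeta$.

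Call $(Y,\iota)$ a *symmetric pair* in either of these situations:

- $Y$ is the scheme $\Theta_x\cap\Theta_y$ with $x\neq y$, and $\iota=\iota_{x+y}$;
- $Y$ is the scheme $\theta=D\theta=0$ with $D\ne0$, and $\iota=-1$.

**Lemma 1.** *If $(Y,\iota)$ is a symmetric pair and $\eta\in N$ is killed by $I_Y$, then $\iota^*\eta=-\eta$.*

*Proof.* In the second situation put $x=y=0$. In both, $Y$ is cut out on $\Theta_x$ by a nonzero section $\sigma$ of $L_y|_{\Theta_x}$.

Write $\eta=\partial\xi$. Then $\theta_x\xi$ is a cocycle with values in $L_x$. Since $H^1(L_x)=0$, we can subtract a coboundary from $\xi$ and assume $\theta_x\xi=0$. Now $\sigma\xi$ is a well-defined cocycle with values in $L_y$, so it too is a coboundary. It follows that $\xi$ is the polar part along $\Theta_x$ of $s/(\theta_x\sigma)$, for some $s\in H^0(L_x\otimes L_y)$.

If $\sigma=\theta_y$, then $f=s/(\theta_x\theta_y)$ is $\iota$-invariant by (C). Hence $\partial f=\xi+\iota^*\xi$, and applying $\partial$ gives the claim.

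If $\sigma=D\theta$, then $s/\theta^2$ is even by (C). At the generic point of $\Theta$, the function $\theta/D\theta$ is independent of the local equation modulo $\theta^2$, and it is odd modulo $\theta^2$. So $\xi$ is odd, and hence so is $\eta$. ∎

### Cycle classes

A codimension-two subvariety with generic point $\zeta$ has a fundamental class
$$\begin{bmatrix}df_1\wedge df_2\\ f_1,\ f_2\end{bmatrix}\in H^2_\zeta(\Omega^2_X),$$
where $f_1,f_2$ generate $\mathfrak m_\zeta$. This class is nonzero and is killed by $\mathfrak m_\zeta$. It is a Cousin cocycle representing the cycle class in $H^2(X,\Omega_X^2)$. By linearity, each codimension-two cycle $c$ defines
$$\delta_c\in C^2\otimes H^0(\Omega^2_X),$$
compatibly with automorphisms of $X$.

Let $\operatorname{cl}(c)$ be the class of $c$ in $H^4_{\rm crys}(X/W(k))$, or in $H^4_{\rm dR}(X)$ in characteristic zero. We need the following standard properties; see [Gr] for cycle classes and [Il] for the cohomology of abelian varieties.

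**(D)** The map $\operatorname{cl}$ respects rational equivalence and products of divisors. Its target is torsion-free, and translations and $-1$ act trivially on it. If $\operatorname{cl}(c)=0$, then $\delta_c\in N\otimes H^0(\Omega_X^2)$.

For the last assertion, the crystalline class reduces to the de Rham class. The Hodge–de Rham spectral sequence of $X$ degenerates, so the de Rham class determines the class in $H^2(\Omega^2_X)$.

For an ideal sheaf $I$ of codimension at least two, put
$$[I]=\sum_{\operatorname{codim}\zeta=2}\operatorname{length}(\mathcal O_{X,\zeta}/I_\zeta)\,\overline{\{\zeta\}}.$$
We write $[f_1,f_2,f_3]$ when $I$ has these local generators. For points $x,y,z$, we abbreviate $[\theta_x,\theta_y,\theta_z]$ to $[x,y,z]$.

**Proposition 2 (rhombus law).** *Let $(Y,\iota)$ be a symmetric pair. If $I,I'\supseteq I_Y$ and $\operatorname{cl}[I]=\operatorname{cl}[I']$, then there is an equality of cycles*
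$$[I]+\iota^*[I]=[I']+\iota^*[I'].$$

*Proof.* Suppose the difference of the two sides is nonzero. Divide it by the greatest common divisor of its coefficients, and call the result $c$. Then $c$ is supported on $Y$ and is $\iota$-invariant. By (D), including torsion-freeness, $\operatorname{cl}(c)=0$.

The coordinates of $\delta_c$ in a basis of $H^0(\Omega_X^2)$ therefore lie in $N$. They are killed by $I_Y$, so they are odd by Lemma 1. They are also even, because $\iota$ fixes $c$ and every invariant 2-form. Since $2\ne0$ in $k$, we get $\delta_c=0$. Thus every coefficient of $c$ vanishes in $k$. This is impossible, as their greatest common divisor is 1. ∎

The required equalities of classes come from the next lemma.

**Lemma 3.** *Let $I,I'$ be ideal sheaves strictly containing $(\theta_x)$. Let $\sigma,\sigma'$ be nonzero sections on $\Theta_x$ of translates of $L$. If $\sigma'I=\sigma I'$ locally on $\Theta_x$, then $\operatorname{cl}[I]=\operatorname{cl}[I']$.*

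*Proof.* Take colengths in the one-dimensional local domains of $\Theta_x$. This gives
$$[\theta_x,\sigma']+[I]=[\theta_x,\sigma]+[I'].$$
Both $[\theta_x,\sigma]$ and $[\theta_x,\sigma']$ have class $c_1(L)^2$. ∎

## 4. Invariant loci in the theta divisor

**Lemma 4.** *Let $Z\subset\Theta$ be a nonempty closed set, of pure codimension two in $X$, invariant under a nonzero translation. Then $\Theta$ is regular at the generic point of some component of $Z$.*

In characteristic zero $\Theta$ is normal [EL], so there is nothing to prove. In characteristic $p$ we use the following theorem of Hacon and Patakfalvi [HP, Theorem 1.3.1]; compare also their Theorem 1.3.4.

Let $\Phi$ be the functor $R\mathcal Hom(-,\mathcal O_X[g])$ followed by the Fourier–Mukai transform. It is an anti-equivalence $D^b(X)\to D^b(\widehat X)$. Let $\nu:V\to X$ be a morphism from a projective variety. Let $M\subset\nu_*\omega_V$ be the stable image of the Frobenius trace, so that the maps $F^e_*M\to M$ are surjective. The theorem states that
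$$\varinjlim_e\mathcal H^i(\Lambda_e)=0\quad\text{for }i<0,\qquad\text{where }\Lambda_e=\Phi(F^e_*M).\tag{1}$$
By duality and base change, $\Lambda_e$ lies in degrees $[-g,0]$. The support of $\mathcal H^0(\Lambda_0)$ is $\{P:H^0(M\otimes P^{-1})\neq0\}$.

*Proof of Lemma 4.* Put $T=\{x:Z\subset\Theta_x\}$. Let $B\ne X$ be the reduced identity component of the stabilizer of $Z$.

The closed set $Z+T\subset\Theta$ is invariant under a nonzero translation, and $\Theta$ is not. So $\dim(Z+T)=g-2$. For components $Z_i$ of $Z$ and $T_j$ of $T$, the translate $Z_i+x$ is therefore independent of $x\in T_j$. Hence $T$ lies in finitely many cosets of $B$.

Suppose $\Theta$ is singular along all of $Z$, and take $V$ to be its normalization. The conductor vanishes on $Z$, so $M\subset I_Z\cdot\omega_\Theta$. On the smooth locus, $M=\omega_\Theta$. For $x\neq0$, the space $H^0(L_x|_\Theta)$ is spanned by $\theta_x$. Therefore
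$$H^0(M\otimes L_x\otimes L^{-1})=0\quad\text{for }x\notin T.$$
Identifying $X$ with $\widehat X$, we see that $\mathcal H^0(\Lambda_0)$ is supported on finitely many cosets of $B$.

For complexes in degrees $[-g,-1]$, a composite of $g$ maps that vanish on cohomology is zero. By (1) and coherence, $\tau_{<0}\Lambda_0\to\Lambda_e$ is therefore zero for large $e$. So $\Lambda_0\to\Lambda_e$ factors through $\mathcal H^0(\Lambda_0)$. Equivalently, $F^e_*M\to M$ factors through
$$G=\Phi^{-1}\mathcal H^0(\Lambda_0),$$
and hence through the sheaf $\mathcal H^0(G)$.

Let $q:X\to\widehat B$ be dual to $B\subset\widehat X$. Filter $\mathcal H^0(\Lambda_0)$ by sheaves on reduced cosets of $B$. By the exchange formulas of [Mu, §3], $G$ is an iterated extension of complexes $q^*G'\otimes P$ with $P\in\operatorname{Pic}^0X$.

Restrict to the geometric generic fibre $X'$ of $q$, an abelian variety of positive dimension. Homogeneous vector bundles on $X'$ form an abelian subcategory closed under extensions. So $\mathcal H^0(G)|_{X'}$ is a vector bundle.

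The restrictions of $F^e_*M$ and $M$ are nonzero torsion sheaves, with support the ample divisor $\Theta\cap X'$. A surjection between them cannot factor through a vector bundle. This is a contradiction. ∎

## 5. Vanishing of the obstructions

In cases (H) and (T), put $\tau=\theta_{u+v}$. In case (F), put $v=0$ and $\tau=D\theta_u$. In all cases $\tau$ defines a section of $L_{u+v}$ on $Y=\Theta_u\cap\Theta_v$. Let
$$J=\bigl((\theta_u,\theta_v):\tau\bigr)\subset\mathcal O_X$$
be its annihilator.

**Proposition 5.** *No nonzero element of $N$ is killed by $J$.*

*Proof.* Suppose $\eta\neq0$ is such an element, and let $\Sigma=\{\zeta:\eta_\zeta\ne0\}$. Then
$$\tau\notin(\theta_u,\theta_v)\quad\text{at every point of }\Sigma.\tag{2}$$

**Case (H).** On $\Theta_u$ we have $\theta_{u+v}/\theta_v=-\theta_{u+w}/\theta_w$. So $J$ is symmetric in $u,v,w$, and it contains $\theta_u,\theta_v,\theta_w$. By Lemma 1, $\Sigma$ is stable under $\iota_{u+v}$, $\iota_{u+w}$ and $\iota_{v+w}$. It is therefore stable under translation by each element of
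$$\Delta=\{\pm(u-v),\ \pm(u-w),\ \pm(v-w)\}.$$

By Lemma 4, choose $\zeta\in\Sigma$ such that $\mathcal O_{\Theta_u,\zeta}$ is a discrete valuation ring. Choose $h\in\Delta$ minimizing the valuation of $\theta_{u+h}$. Write $h=v'-u'$ for a permutation $(u',v',w')$ of $(u,v,w)$. After replacing $\zeta$ by $\zeta+u-u'$ and relabelling, we may assume $h=v-u$. Minimality gives
$$\theta_w,\ \theta_{u+v-w}\in(\theta_u,\theta_v)\quad\text{at }\zeta.\tag{3}$$

On $\Theta_w$, relation (H) gives the equality of ideals
$$\theta_{u+w}\cdot(\theta_u,\theta_v)=\theta_u\cdot(\theta_{u+w},\theta_{v+w}).$$
Apply Lemma 3 and then $\iota_{u+v+w}$:
$$\operatorname{cl}[u,v,w]=\operatorname{cl}[w,u+w,v+w]=\operatorname{cl}[u,v,u+v].$$
The rhombus law on $Y$ now reads
$$[u,v,w]+[u,v,u+v-w]=[u,v,u+v]+[u,v,0].$$

Let $m$ be the length of $\mathcal O_{Y,\zeta}$. By (3), the left side has coefficient $2m$ at $\zeta$. Each term on the right has coefficient at most $m$, so both have coefficient $m$. Thus $\theta_{u+v}\in(\theta_u,\theta_v)$ at $\zeta$, contradicting (2).

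**Case (T).** Here $J$ contains $\theta,\theta_u,\theta_v$. By Lemma 1, $\Sigma$ is stable under $\iota_u$, $\iota_v$ and $\iota_{u+v}$. It is therefore stable under $-1$ and under translation by $u$ and $v$.

By Lemma 4, choose $\zeta\in\Sigma$ at which $\Theta$ is regular. Let $o(x)$ and $d$ be the valuations of $\theta_x$ and $D\theta$ in $\mathcal O_{\Theta,\zeta}$. By the symmetry between $u$ and $v$, assume $o(u)\le o(v)$. Translating (T) gives, on $\Theta$,
$$\theta_{-u}\theta_v\doteq\theta_{v-u}D\theta,\qquad\theta_{-v}\theta_u\doteq\theta_{u-v}D\theta.\tag{4}$$

Condition (2) at $\zeta-v$ and at $\zeta-u$ says that $o(u)<o(u-v)$ and $o(v)<o(v-u)$. The second inequality and (4) give $d<o(-u)$. The same argument at $-\zeta$ gives $d<o(u)$.

By (4), we have $\theta_{-v}\cdot(\theta_u,D\theta)=D\theta\cdot(\theta_{u-v},\theta_{-v})$ on $\Theta$. Lemma 3 and a translation give
$$\operatorname{cl}[\theta,\theta_u,D\theta]=\operatorname{cl}[0,u-v,-v]=\operatorname{cl}[0,u,v].$$
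The rhombus law on $\Theta\cap\Theta_u$ reads
$$[0,u,v]+[0,u,u-v]=[\theta,\theta_u,D\theta]+\iota_u^*[\theta,\theta_u,D\theta].$$
At $\zeta$ the left side has coefficient $2o(u)$. The right side has coefficient at most $d+o(u)<2o(u)$. This is a contradiction.

**Case (F).** Here $J$ contains $\theta,\theta_u,D\theta$. Apply Lemma 1 to both kinds of symmetric pair. It shows that $\Sigma$ is stable under $\iota_u$ and $-1$, hence under translation by $u$.

Choose $\zeta\in\Sigma$ at which $\Theta$ is regular, and define $o$ and $d$ as before. Condition (2) at $\iota_u\zeta$ says that $d<o(u)$. The same argument at $-\zeta$ gives $d<o(-u)$.

By (F), the local function $E=D\theta\,D\theta_u/\theta_u$ is regular on $\Theta$. By (2) at $\zeta$, its valuation is less than $d$. On $\Theta$ we have
$$\theta_u\cdot(D\theta,E)=D\theta\cdot(\theta_u,D\theta_u).$$
In particular the ideal $I=(\theta,D\theta,E)$ is globally defined. Lemma 3 and the involution $\iota_u$ give $\operatorname{cl}[I]=\operatorname{cl}[\theta,D\theta,\theta_u]$. The rhombus law on $\{\theta=D\theta=0\}$ reads
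$$[I]+(-1)^*[I]=[\theta,D\theta,\theta_u]+[\theta,D\theta,\theta_{-u}].$$
At $\zeta$ the right side has coefficient $2d$, and the left side has a smaller one. This is a contradiction. ∎

## 6. Extending the net

Let $A$ be a point of $X$ with values in a local Artin $k$-algebra $R$. Using (A), regard
$$s_1=\theta_{A+u}\theta_v,\qquad s_2=\theta_{A+v}\theta_u,\qquad s_3=\theta_A\theta_{u+v}$$
as sections of $L_A\otimes L_{u+v}$ on $X_R$. In case (F), define $s_3$ instead as the coefficient of $\epsilon$ in $\theta_{A-\epsilon D}\theta_{u+\epsilon D}$, where $\epsilon^2=0$.

These definitions involve choices of isomorphisms of line bundles. The choices are unique up to units of $R$ or $R[\epsilon]$, so they extend whenever $A$ is extended to a thickening. In every case $s_1$ and $s_2$ vanish on $Y$, and $s_3\doteq\theta_A\tau$ on $\Theta_u$.

**Proposition 6.** *There is an integral closed curve $C\subset X$ through $0$ such that, for every point $A\in C\setminus\{0\}$, the section $s_3$ is a linear combination of $s_1$ and $s_2$.*

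*Proof.* We construct compatible points $A\in X(k[t]/t^n)$ with $A\equiv0\pmod t$, and compatible choices of isomorphisms, such that
$$s_1-s_2=t\,s_3.\tag{5}$$
For $n=1$, take $s_1=s_2$.

Given a solution modulo $t^n$, extend all the data arbitrarily modulo $t^{n+1}$. Then
$$s_1-s_2-t\,s_3=t^ne,\qquad e\in H^0(L_u\otimes L_v).$$
On $Y$, the left side is a multiple of $\tau$, so $Je\subset I_Y$.

Let $\xi$ be the polar part along $\Theta_u$ of $f=e/(\theta_u\theta_v)$. For a local section $h$ of $J$, write $he=\alpha\theta_u+\beta\theta_v$. Then $h\xi=\partial(\beta/\theta_u)$ locally, so $h\,\partial\xi=0$. Proposition 5 gives $\partial\xi=0$. Thus $\xi$ is a global section of $\mathcal O(\Theta_u)/\mathcal O$. By (B), it is the polar part of $D'\theta_u/\theta_u$ for an invariant vector field $D'$.

Replace $A$ by $A-t^nD'$, keeping all choices modulo $t^n$. This leaves $t\,s_3/s_2$ unchanged. It multiplies $s_1/s_2$ by $1-t^nf'$, where $f'$ is a rational function with polar part $D'\theta_u/\theta_u-D'\theta_v/\theta_v$. So $f$ is replaced by $f-f'$. The only possible pole of this function is a simple pole along $\Theta_v$, so it is a constant $\lambda$. Multiplying $s_1$ by $1-\lambda t^n$ gives (5) modulo $t^{n+1}$.

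We obtain a point $A\in X(k[[t]])$, and it is nonzero. Indeed, if $A=0$, then $s_1/s_2$ is constant on $X$. By (5), so is $s_3/s_2$ modulo $t$. But that function has a pole along $\Theta_u$.

Let $\Gamma\subset X$ be the closed subscheme of points $x$ such that $\theta_x\tau$ vanishes on $Y$. By (5), every truncation of $A$ lies in $\Gamma$. Hence $\Gamma$ contains an integral curve $C$ through $0$.

For a nonzero point $A\in C$, the section $s_3$ vanishes on $Y$. The Koszul resolution of $I_Y$ and the vanishing of $H^1(L_A\otimes L^{-1})$ show that all such sections lie in the span of $s_1$ and $s_2$. ∎

**Reduction of (F) to (T).** In case (F), choose $A\in C\setminus\{0,u\}$. Then
$$s_3=\alpha\,\theta\,\theta_{A+u}+\beta\,\theta_A\theta_u.$$
Here $\alpha\neq0$, because $s_3$ does not vanish on $\Theta_u$. Restricting to $\Theta_u$ and to $\Theta_A$ gives (T) for the pair $(u,A)$. It therefore remains to prove the theorem under (H) or (T).

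## 7. Recovering the curve

This step is a form of Gunning's argument. We give it in full so that its validity in characteristic $p$ is clear. Let $C$ be the curve of Proposition 6, and put $C^\circ=C\setminus\{0,u,v\}$.

**Step 1: any three points of $C^\circ$ satisfy the recurrence.** Fix a function $f$ with divisor $\Theta+\Theta_{u+v}-\Theta_u-\Theta_v$. For $x\in C^\circ$, the section $\theta_x\theta_{u+v}$ vanishes identically on neither $\Theta_u$ nor $\Theta_v$. So both coefficients in Proposition 6 are nonzero. Multiplying that relation by $\theta/(\theta_x\theta_u\theta_v)$ gives $f=\rho_x+\rho'_x$, where
$$\operatorname{div}\rho_x=\Theta+\Theta_{x+u}-\Theta_x-\Theta_u,\qquad\operatorname{div}\rho'_x=\Theta+\Theta_{x+v}-\Theta_x-\Theta_v.$$

For distinct $x,y\in C^\circ$, put
$$F_{xy}=\rho_x-\rho_y=\rho'_y-\rho'_x.$$
Comparing the two expressions shows that the polar divisor of $F_{xy}$ is exactly $\Theta_x+\Theta_y$. The function also vanishes on $\Theta$. By (A),
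$$\operatorname{div}F_{xy}=\Theta+\Theta_{x+y}-\Theta_x-\Theta_y.$$
For distinct $x,x',y\in C^\circ$ we have $F_{xx'}+F_{x'y}+F_{yx}=0$. Hence the sections $\theta_y\theta_{x+x'}$, $\theta_x\theta_{y+x'}$ and $\theta_{x'}\theta_{y+x}$ are linearly dependent.

**Step 2: a divisor identity.** Let $\nu:\widetilde C\to C$ be the normalization. Fix distinct $x,x'\in C^\circ$, with $x$ a smooth point of $C$. By Step 1, near any $y_0\in\widetilde C$ there is a relation
$$\alpha(y)\,\theta_{\nu(y)}\theta_{x+x'}+\beta(y)\,\theta_x\theta_{\nu(y)+x'}+\gamma(y)\,\theta_{x'}\theta_{\nu(y)+x}=0,$$
with regular coefficients not all zero at $y_0$. If one coefficient vanishes at $y_0$, the other two products have equal divisors. Thus $\alpha(y_0)=0$ forces $\nu(y_0)=0$, and $\gamma(y_0)=0$ forces $\nu(y_0)=x$.

Evaluate the relation at a general point $z\in\Theta_x$. The middle term vanishes. Hence $\nu^*\Theta_z$ and $\nu^*\Theta_{z+x}$ agree outside $\nu^{-1}\{0,x\}$.

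At $x$ the first divisor has multiplicity one. Indeed, $z+x$ is a general point of $\Theta$, where by (B) the tangent direction of $C$ at $x$ is transverse to $\Theta$. The second divisor has multiplicity zero at $x$, since $x\ne0$. Therefore
$$\nu^*\Theta_z-\nu^*\Theta_{z+x}=(x)+\bigl(\text{a divisor supported on }\nu^{-1}(0)\bigr).\tag{6}$$

**Step 3: the isomorphism.** Let $\pi:\operatorname{Jac}\widetilde C\to X$ be induced by $\nu$. Let $\pi^\dagger:X\to\operatorname{Jac}\widetilde C$ be its dual with respect to the two principal polarizations. The left side of (6) represents $\pi^\dagger(x)$. Applying $\pi$ gives $\pi\pi^\dagger(x)=x$ for general $x\in C$.

Since $C$ generates the image of $\pi$, we obtain $\pi\pi^\dagger\pi=\pi$. Thus $\pi\pi^\dagger$ and $\pi^\dagger\pi$ are nonzero idempotents fixed by the Rosati involutions. Such an idempotent, unless it is the identity, splits the ppav into a product. Both $X$ and $\operatorname{Jac}\widetilde C$ are indecomposable, so both idempotents are the identity. Hence $\pi$ is an isomorphism of principally polarized abelian varieties. This proves the theorem. ∎
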